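# The Guth–Katz incidence theorem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a sharp bound for incidences between points and lines in $\mathbb C^d$, for every $d$. The hypotheses involve only varieties of explicitly bounded degree, and there is no $\varepsilon$-loss or subpolynomial loss. For $d=3$ we obtain the Guth–Katz bound over $\mathbb C$ with constants at most 6. For $d=4$ we remove the factor $2^{c\sqrt{\log m}}$ from the bound of Sharir and Solomon. We also prove Guth's conjecture on 2-rich points of lines in $\mathbb C^d$. The main tool is a dimension-free inequality for the Hilbert function of a point–line configuration.

## 1. Introduction

Let $P$ be a set of $m\ge1$ points, $L$ a set of $n\ge1$ lines, and $I(P,L)$ their number of incidences. A *variety* is an irreducible closed subset of $\mathbb C^d$. Real configurations are regarded as complex ones. Implied constants depend only on $d$.

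### Previous results

**Three dimensions.** If no plane in $\mathbb R^3$ contains more than $s$ lines of $L$, Guth and Katz [GK] proved
$$I(P,L)=O\big(m^{1/2}n^{3/4}+m^{2/3}n^{1/3}s^{1/3}+m+n\big).\tag{1}$$
Sharir and Solomon [SS1] gave a simpler proof, with a coefficient that is unbounded near $m=n^{3/2}$. Their aim was a method that extends to higher dimensions. They also asked whether (1) can be improved for small $s$.

Following the planar theorem of Lewko [Le] and Miao–Xie [MX], Pham, Shen, Tran and Xue [PSTX] proved the bound $O(m^{1/2}(n^{3/2}+ns)^{1/2}+m+n)$ over $\mathbb C$ and in large characteristic. Its plane term is larger than that of (1).

**Four dimensions.** Suppose also that no hyperplane or quadric in $\mathbb R^4$ contains more than $q$ lines. Sharir and Solomon [SS2] proved
$$I(P,L)\le 2^{c\sqrt{\log m}}\big(m^{2/5}n^{4/5}+m\big)+O\big(m^{1/2}n^{1/2}q^{1/4}+m^{2/3}n^{1/3}s^{1/3}+n\big).\tag{2}$$

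**All dimensions.** The bounds of Sharir, Sheffer and Solomon [SSS] lose a factor $m^\varepsilon$ and involve varieties whose degree depends on $\varepsilon$. Walsh [W] obtained the sharp exponents in $\mathbb R^d$, and weaker ones over arbitrary fields, in terms of
$$\mathcal D_j=\max_{\dim W=j}\frac{\#\{\ell\in L:\ell\subset W\}}{\deg W}.$$
Here $W$ ranges over varieties of *all* degrees, whereas (1) involves only planes. Guth [G, Conjecture 4.1] conjectured that only doubly ruled varieties matter for 2-rich points, and [W] leaves this open. Tidor, Yu and Zakharov [TYZ] extend Walsh's method to higher-dimensional flats, again in terms of varieties of all degrees.

### New results

Put $\delta_j=j(j-1)^{j-1}$, so that $\delta_1=1$, $\delta_2=2$ and $\delta_3=12$.

**Theorem 1.** Let $P$ and $L$ lie in $\mathbb C^d$, $d\ge2$. Let $s_j$ be the largest number of lines of $L$ contained in

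- a plane, if $j=2$;
- a 3-dimensional variety of degree at most 2, if $j=3$;
- a $j$-dimensional variety of degree at most $\delta_j$, if $j\ge4$.

In particular $s_d=n$. Then
$$I(P,L)=O\Big(m+n+\sum_{j=2}^d m^{\frac2{j+1}}\,n^{\frac{j-1}{j+1}}\,s_j^{\frac1{j+1}}\Big).$$

Every term of the sum is needed (Section 7). The case $d=3$ is (1) over $\mathbb C$. The case $d=4$ is (2) over $\mathbb C$ without the factor $2^{c\sqrt{\log m}}$.

Since $s_j=O(\mathcal D_j)$, Theorem 1 implies Walsh's real bound for lines, and it can be stronger by a power of $n$. For example, lines on a fixed ruled surface that lies in no hypersurface of degree at most $\delta_d$ have $\mathcal D_2\asymp n$, but $s_j=O(1)$ for all $j<d$.

Call a variety *doubly ruled* if it contains at least two lines through its general point.

**Theorem 2.** Let $\sigma_j$ be the largest number of lines of $L$ in a doubly ruled $j$-dimensional variety of degree at most $\delta_j$. For every integer $r\ge2$, the number of points of $\mathbb C^d$ on at least $r$ lines of $L$ is
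$$O\Big(\frac nr+\frac nr\sum_{j=2}^d\Big(\frac{\sigma_j}{r^2}\Big)^{1/(j-1)}\Big).$$
In particular, if $\sigma_j\le n^{(j-1)/(d-1)}$ for $2\le j<d$, this number is $O\big(n^{d/(d-1)}r^{-(d+1)/(d-1)}+n/r\big)$.

The case $r=2$ proves Guth's conjecture and adds an explicit degree bound.

In three dimensions we prove more.

**Theorem 3.**

(a) If $P$ and $L$ lie in $\mathbb C^3$ and no plane contains more than $s$ lines of $L$, then
$$I(P,L)\le 6m^{1/2}n^{3/4}+5m^{2/3}n^{1/3}s^{1/3}+5m+2n.$$

(b) If $P$ and $L$ lie in $\mathbb R^3$ and $s\le2$, then for every $\varepsilon>0$,
$$I(P,L)\le\varepsilon\, m^{1/2}n^{3/4}+C_\varepsilon(m+n).$$

Part (b) answers the first case of the question in [SS1]. We do not improve the exponents of (1). They are optimal for $s\ge\sqrt n$, and we leave the range $3\le s=o(\sqrt n)$ open.

### Method and credit

Lemma 4 replaces polynomial partitioning. Its proof builds on the scaling method for design matrices [BDWY, DSW, DGOS] and uses a potential function as in Barthe [B]. Dvir and Gopi [DG] had the idea of applying design matrices to polynomials on rich lines. The new point is to scale the whole space of polynomials on each line at once, which gives the sharp estimate.

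The flat-point argument in Section 4 comes from Guth and Katz and from [EKS]. Lemma 8 is a flecnode-type statement in the spirit of [La, GZ]. Tools with a purpose similar to Lemmas 7 and 8 appear in [TYZ], but we do not use them. Lemma 9 adapts the arguments of Campana, Nadel and Kollár–Miyaoka–Mori on chains of rational curves; see [Ko].

## 2. Cores

For a finite set $Q$, let $L(Q)$ be the set of lines of $L$ that meet $Q$. Let $k,r>0$ be real. A nonempty finite set $Q$ is a **$(k,r)$-core** (for $L$) if each point of $Q$ lies on at least $r$ lines of $L$, and each line of $L(Q)$ contains at least $k$ points of $Q$. We use four simple facts.

**Pruning.** If no subset of $P$ is a $(k,r)$-core for a subset of $L$, then
$$I(P,L)\le(\lceil k\rceil-1)n+(\lceil r\rceil-1)m.\tag{3}$$
Indeed, repeatedly delete lines with fewer than $k$ remaining points and points on fewer than $r$ remaining lines. No point survives.

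**Vanishing.** A polynomial of degree less than $k$ that vanishes on a $(k,r)$-core $Q$ vanishes on every line of $L(Q)$.

**Cutting.** If $\deg h\le e<k$ and $h$ does not vanish on all of $Q$, then $Q\setminus Z(h)$ is a $(k-e,r)$-core. Indeed, a line meeting $Q\setminus Z(h)$ has at most $e$ points in $Z(h)$. The parameter $r$ does not change.

**Components.** Join two points of $Q$ if they lie on a common line of $L$. Each connected component is a $(k,r)$-core.

## 3. The Hilbert function of a core

Let $H_X(D)$ be the dimension of the space of functions on $X\subset\mathbb C^d$ given by polynomials of degree at most $D$.

**Lemma 4.** Let $Q$ be a $(k,r)$-core, and let $D\ge0$ be an integer with $\theta:=(D+1)/k<1$. Then
$$H_Q(D)\le\frac{\theta}{1-\theta}\cdot\frac{|Q|}{r}\qquad\text{and}\qquad H_Q(D)\le\frac{(D+1)\,|L(Q)|}{(1-\theta)\,r^2}.$$

*Proof.* Put $a=D+1$. For $\ell\in L(Q)$, put $Q_\ell=Q\cap\ell$ and $\theta_\ell=a/|Q_\ell|\le\theta$. Let $A_\ell$ be the $|Q_\ell|\times a$ Vandermonde matrix of $Q_\ell$ in an affine coordinate on $\ell$. All its maximal minors are nonzero.

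*Step 1: scaling.* For $u\in\mathbb R^Q$, let $A_\ell(u)$ be $A_\ell$ with row $p$ multiplied by $e^{u_p/2}$. Let $\Pi_\ell$ be the orthogonal projection of $\mathbb C^{Q_\ell}$ onto its column space. Write $u(B)=\sum_{p\in B}u_p$, and define
$$\varphi(u)=\sum_{\ell\in L(Q)}\Big(\log\det\big(A_\ell(u)^*A_\ell(u)\big)-\theta_\ell\,u(Q_\ell)\Big).$$
Differentiation gives
$$\frac{\partial\varphi}{\partial u_p}=\sum_{\ell\ni p}\big(\Pi_\ell(p,p)-\theta_\ell\big).$$

We check that $\varphi$ attains a minimum. By Cauchy–Binet, the determinant for $\ell$ is $\sum_Bc_Be^{u(B)}$, where $B$ runs over the $a$-subsets of $Q_\ell$ and every $c_B$ is positive. The average of $u(B)$ over these subsets is $\theta_\ell u(Q_\ell)$. Hence $\varphi\ge\psi-\mathrm{const}$, where
$$\psi(u)=\sum_\ell\Big(\max_Bu(B)-\operatorname*{avg}_B\,u(B)\Big).$$
The function $\psi$ is continuous, nonnegative and positively homogeneous. Since $0<a<|Q_\ell|$, it vanishes only on the subspace $N$ of vectors that are constant on every $Q_\ell$. So $\varphi$ tends to infinity on $N^\perp$. It is also invariant under translation by $N$, and therefore attains a minimum.

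Fix a minimizer $u$, and let $r_p\ge r$ be the number of lines through $p$. Then
$$t_p:=\sum_{\ell\ni p}\Pi_\ell(p,p)=\sum_{\ell\ni p}\theta_\ell\le\theta r_p,\qquad\sum_pt_p=a\,|L(Q)|.$$
Put $b_p=r_p-t_p\ge(1-\theta)r_p$.

*Step 2: a matrix that fixes all polynomials.* Define a $Q\times Q$ matrix $M$ by $M(p,q)=\Pi_\ell(p,q)/b_p$ if $p\ne q$ lie on $\ell\in L$, and $M(p,q)=0$ otherwise. This is well defined because two points lie on at most one line.

Let $\deg f\le D$, and put $y_p=e^{u_p/2}f(p)$. Each $\Pi_\ell$ fixes $y|_{Q_\ell}$. Summing the $p$-th coordinate of these identities over $\ell\ni p$ gives
$$r_py_p=t_py_p+b_p(My)_p.$$
Thus $My=y$, so $M$ is the identity on a subspace of dimension $H_Q(D)$. Its squared Frobenius norm is therefore at least $H_Q(D)$.

An orthogonal projection satisfies $\sum_{q\ne p}|\Pi(p,q)|^2=\Pi(p,p)-\Pi(p,p)^2$. Using this and Cauchy–Schwarz,
$$H_Q(D)\le\sum_p\frac1{b_p^2}\sum_{\ell\ni p}\big(\Pi_\ell(p,p)-\Pi_\ell(p,p)^2\big)\le\sum_p\frac{t_p-t_p^2/r_p}{b_p^2}=\sum_p\frac{t_p}{r_pb_p}.$$
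The first inequality of the lemma follows from $t_p/b_p\le\theta/(1-\theta)$. The second follows from $r_pb_p\ge(1-\theta)r^2$. ∎

**Corollary 5.** Let $a\ge1$ be an integer and $r\ge2$. If a plane contains a $(2a,r)$-core $Q$, then it contains more than $ar^2/4$ lines of $L$.

*Proof.* The lines of $L(Q)$ lie in the plane. There are more than $2a$ of them, since each point of $Q$ on a given line lies on another line. By vanishing, no nonzero polynomial on the plane of degree less than $a$ vanishes on $Q$. So $H_Q(a-1)=a(a+1)/2$. Apply Lemma 4 with $\theta=1/2$. ∎

## 4. Three dimensions

Let $e\ge1$ be an integer. If no nonzero polynomial of degree less than $e$ vanishes on a $(3e,r)$-core $Q\subset\mathbb C^3$, then Lemma 4 with $\theta=1/3$ gives
$$|L(Q)|\ge\frac{2r^2}{3e}\binom{e+2}3>\frac{e^2r^2}9.\tag{4}$$

**Lemma 6.** Let $a\ge1$ be an integer and $r\ge6$. If a nonzero polynomial of degree less than $a$ vanishes on a $(3a,r)$-core in $\mathbb C^3$, then some plane contains more than $ar^2/4$ lines of $L$.

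*Proof.* Choose the least $e$ such that a nonzero polynomial $f$ of degree $e$ vanishes on some $(2a+e,r)$-core $Q$. Then $1\le e<a$. By minimality, no nonzero polynomial of smaller degree vanishes on $Q$. So (4) gives $|L(Q)|>4e^2$.

The polynomial $f$ is irreducible. Otherwise write $f=gh$ with nonconstant factors. Then $h$ does not vanish on all of $Q$, and $g$ vanishes on the $(2a+\deg g,r)$-core $Q\setminus Z(h)$. This contradicts minimality.

Suppose $e\ge2$. Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the coordinate vectors, and put
$$F_{ij}=(\nabla f\times\mathbf e_i)^{T}\,(\operatorname{Hess}f)\,(\nabla f\times\mathbf e_j).$$
These polynomials have degree at most $3e-4<2a+e$. They vanish at singular points of $Z(f)$. At a smooth point they all vanish exactly when the Hessian form vanishes on the tangent plane. This holds at every smooth point in $Q$, since at least three lines of $Z(f)$ pass through it.

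So each $F_{ij}$ vanishes on $Q$, and hence on more than $4e^2$ lines of $Z(f)$. By Bézout's theorem, $f$ divides $F_{ij}$. Near a smooth point, $Z(f)$ is then the graph of a function with zero Hessian. So $Z(f)$ is a plane, contradicting $e\ge2$.

Hence $e=1$, and Corollary 5 applies. ∎

**Proof of Theorem 3(a).** Put
$$T_1=m^{1/2}n^{3/4},\qquad T_2=m^{2/3}n^{1/3}s^{1/3},$$
$$a=\Big\lceil\frac{\max(T_1,T_2)}n\Big\rceil,\qquad r=\max\Big\{6,\ \frac{3\sqrt n}a,\ 2\sqrt{\frac sa}\Big\}.$$
Suppose some subset of $L$ has a $(3a,r)$-core. Since $ar^2/4\ge s$, Lemma 6 shows that no nonzero polynomial of degree less than $a$ vanishes on it. Then (4) gives $n>a^2r^2/9\ge n$, a contradiction.

So (3) applies, and gives
$$I(P,L)\le3\max(T_1,T_2)+2n+\max\{5m,\,3T_1,\,2T_2\}.$$
This is at most the stated bound. ∎

**Proof of Theorem 3(b).** We combine Lemma 6 with Solymosi's idea [So] of applying a removal argument inside a cell. We use two known results.

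- *Polynomial partitioning* [GK]. For finite $Q\subset\mathbb R^3$ and an integer $a\ge1$, there is a nonzero real polynomial $f$ of degree at most $a$ such that each component (*cell*) of $\mathbb R^3\setminus Z(f)$ contains at most $C|Q|/a^3$ points of $Q$.
- *The Ruzsa–Szemerédi theorem* [RS]. Fix $\gamma>0$ and let $N$ be large. Among any $\gamma N^2$ triples on $N$ points, any two sharing at most one point, there are three that meet pairwise in three distinct points.

Put $a=\lceil\varepsilon T_1/n\rceil$ and $r=\max(R,\varepsilon T_1/m)$, where $R=R(\varepsilon)\ge6$ is large. Then $a^3r\ge\varepsilon^4m$. Suppose $Q\subset P$ is a $(6a,r)$-core for a subset of $L$, and partition it with a polynomial $f$ as above.

Lemma 6, with $2a$ in place of $a$, shows that $f$ does not vanish on all of $Q$. So $Q'=Q\setminus Z(f)$ is a $(5a,r)$-core.

Each line of $L(Q')$ meets at most $a+1\le2a$ cells. So all but at most $4a$ of its points in $Q'$ can be grouped into disjoint triples, each inside one cell. This gives at least $r|Q'|/15$ triples in total.

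Some cell with $N\ge1$ points therefore contains at least $rN/15$ triples. Any two triples share at most one point, so $N\ge r/15\ge R/15$. Also $N\le C\varepsilon^{-4}r$, so the cell has at least $\varepsilon^4N^2/(15C)$ triples.

For large $R$, three of the triples meet pairwise in three distinct points. Triples on one line are disjoint, so these three lie on distinct lines. The lines form a triangle and are coplanar, a contradiction.

Now (3) gives $I(P,L)\le7\varepsilon T_1+6n+Rm$. Rescale $\varepsilon$. ∎

## 5. Three geometric lemmas

### Equations with independent gradients

Say that a finite set $Q$ has **type $(j,D)$** if some polynomials of degree at most $D$ vanish on $Q$ and their common zero set has dimension at most $j$ at every point of $Q$.

**Lemma 7.** Let $Q\ne\emptyset$ have type $(j,D)$, with $1\le j<d$ and $D\ge1$. There is a polynomial $h$ of degree at most $2d^2D$ such that $Q'=Q\setminus Z(h)$ is nonempty and one of the following holds.

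(a) $Q'$ has type $(j-1,d^2D)$.

(b) There are $d-j$ polynomials of degree at most $dD$ that vanish on $Q'$ and have linearly independent gradients at every point of $Q'$.

*Proof.* We may assume that $D$ is an integer. Let $\mathfrak a\ne0$ be the ideal generated by the given polynomials. We use its multiplier ideals $\mathcal J(t)=\mathcal J(\mathfrak a^t)$ and its local log canonical thresholds $c(p)$. The following facts are standard [Laz, Chapter 9].

1. For $p\in Z(\mathfrak a)$, the number $c(p)$ is rational and $0<c(p)\le d$. Moreover $Z(\mathcal J(t))=\{p\in Z(\mathfrak a):c(p)\le t\}$.
2. If $t=c(p)$, then $\mathcal J(t)$ is radical near $p$. Indeed, near $p$ it is defined by vanishing to order one along certain divisors of a log resolution.
3. For rational $0<t\le d$, the ideal $\mathcal J(t)$ is generated by polynomials of degree at most $dD$.

To see fact 3, homogenize the generators to degree $D$. Nadel vanishing gives $H^i(\mathbb P^d,\mathcal J(t)\otimes\mathcal O(N))=0$ whenever $i>0$ and $N+d+1>tD$. So $\mathcal J(t)$ is $dD$-regular, and $\mathcal J(t)\otimes\mathcal O(dD)$ is globally generated.

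Let $t=\max_{p\in Q}c(p)$, attained at $p_0$. Choose a rational $t'\in(0,t)$ larger than every other value of $c$ on $Q$. By facts 1 and 3, some $h_1\in\mathcal J(t')$ of degree at most $dD$ is nonzero at $p_0$. Every point $p$ of $Q_1=Q\setminus Z(h_1)$ has $c(p)=t$.

Choose generators of $\mathcal J(t)$ of degree at most $dD$. They vanish on $Q_1$. Near each point of $Q_1$ they define a reduced scheme of dimension at most $j$. Consider the minors of order $d-j$ of their Jacobian matrix.

If some minor $h_2$ is nonzero at a point of $Q_1$, then (b) holds with $h=h_1h_2$.

Otherwise all these minors vanish on $Q_1$. They do not all vanish on any $j$-dimensional component through a point of $Q_1$, because such a component is generically reduced. So the generators and the minors together give (a), with $h=h_1$. ∎

### Removing the exceptional lines

For a variety $W$ and a subset $X\subset W$, put
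$$\Sigma_X=\{(x,[v])\in X\times\mathbb P^{d-1}:x+\mathbb Cv\subset W\}.$$
Call a dense open set $U\subset W$ **regular** if $\Sigma_U\to U$ is flat for some scheme structure on $\Sigma_U$. Flatness is preserved by base change, so a regular set has the following property.

$(*)$ For every variety $Y\subset W$ that meets $U$, every irreducible component of $\Sigma_{Y\cap U}$ dominates $Y$.

**Lemma 8.** Let $f_1,\dots,f_c$ have degree at most $D$, where $D\ge1$. Let $W$ be a component of $Z=Z(f_1,\dots,f_c)$ on which their gradients are generically independent. Then there is a polynomial $g$ of degree $O(D)$ such that $W\setminus Z(g)$ is regular.

*Proof.* Let $\partial=\sum_iv_i\,\partial/\partial x_i$ act on $\mathbb C[x,v]$. Let $J_t$ be the ideal generated by all $\partial^if_b$ with $0\le i\le t$, and let $J_\infty=\bigcup_tJ_t$. Then $(x,v)\in Z(J_\infty)$ exactly when $x+\mathbb Cv\subset Z$.

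Call a component $S$ of $Z(J_t)$ *bad* if the closure of its projection to the $x$-space is $W$ and $S\not\subset Z(J_\infty)$.

*Step 1: for some $T=T(d)$, the set $Z(J_T)$ has no bad component.*

Let $t\ge1$, and let $S$ be a bad component of $Z(J_t)$, with prime ideal $\mathfrak p$. The $f_b$ generate the ideal of $W$ at its generic point. So $(\mathbb C[x,v]/J_t)_{\mathfrak p}$ is the localization, at a minimal prime, of a quotient of $\mathbb C(W)[v]$ by polynomials of degree at most $t$. By Bézout's theorem its length $\mu$ is at most $t^d$.

If $\partial\mathfrak p\subset\mathfrak p$, then $J_\infty\subset\mathfrak p$, which is excluded. So there is $h\in\mathfrak p$ with $\partial h\notin\mathfrak p$. Since the length is $\mu$, we have $wh^\mu\in J_t$ for some $w\notin\mathfrak p$. Then $\partial^\mu(wh^\mu)$ lies in $J_{t+\mu}$, and
$$\partial^\mu(wh^\mu)\equiv\mu!\,w\,(\partial h)^\mu\not\equiv0\pmod{\mathfrak p}.$$
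Hence $S\not\subset Z(J_{t+t^d})$.

Every bad component of $Z(J_{t+t^d})$ lies in a bad component of $Z(J_t)$, and we have just shown that the inclusion is strict. So passing from $t$ to $t+t^d$ lowers the largest dimension of a bad component. Starting from $t=1$, none remains after $2d+1$ steps.

*Step 2: flatness.*

Let $\mathbb A$ be the affine space of tuples of forms $(F_{b,i}(v))_{b\le c,\,1\le i\le T}$, where $F_{b,i}$ has degree $i$. Let $\mathcal Z\subset\mathbb A\times\mathbb P^{d-1}$ be their universal zero scheme. By generic flatness and Noetherian induction, $\mathbb A$ is a finite union of strata $X\setminus Z(G)$ over each of which $\mathcal Z$ is flat. Here $X$ is a variety and $G$ a polynomial. The strata depend only on $d$ and $c\le d$.

The map $\Phi(x)=(\partial^if_b(x,\cdot))_{b,i}$ into $\mathbb A$ has degree at most $D$. It sends a dense subset of $W$ into one stratum $X\setminus Z(G)$, so $\Phi(W)\subset X$. Let $g$ be the product of $G\circ\Phi$ with a maximal Jacobian minor of the $f_b$ that is not identically zero on $W$. Then $\deg g=O(D)$, and $U=W\setminus Z(g)$ is nonempty.

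The pullback of $\mathcal Z$ to $U$ is flat over $U$, so all its components dominate $U$. By Step 1, each of its points represents a line contained in $Z$. Such a line lies in $W$, because $W$ is the only component of $Z$ through a point of $U$. So the underlying set of this flat scheme is $\Sigma_U$. ∎

### Chains of lines span varieties of bounded degree

Fix a regular set $U\subset W$. Call a closed set $Y\subset W$ **saturated** if it contains every line of $W$ that meets $Y\cap U$.

**Lemma 9.** Every $x\in U$ lies in a smallest saturated set $Y(x)$, and this set is irreducible. If $i=\dim Y(x)\ge1$, then $\deg Y(x)\le\delta_i$.

*Proof. Step 1: construction.* Start from any variety $Y_0\subset W$ that meets $U$. If $Y_a$ is not saturated, choose a component $S$ of $\Sigma_{Y_a\cap U}$ that includes a line not contained in $Y_a$. Let $Y_{a+1}$ be the closure of the union of the lines of $S$. It is irreducible, and by $(*)$ it strictly contains $Y_a$.

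This *sweeping process* ends at a saturated variety. By induction, every saturated set containing $Y_0$ contains every $Y_a$. Taking $Y_0=\{x\}$ gives $Y(x)$.

If $y,z\in U$ lie on a common line of $W$, then $Y(y)=Y(z)$ by minimality. By induction on $a$ and Chevalley's theorem, $Y(y)=Y(x)$ for all $y$ in a dense open subset of $Y_a$. In particular this holds for general $y\in Y:=Y(x)$.

*Step 2: free lines.* Call a line through a smooth point $y$ of $Y$ *free* if it equals $y+\mathbb Cv(y)$, where $v$ is a nowhere zero holomorphic map on a neighbourhood of $y$ in $Y$ with $z+\mathbb Cv(z)\subset Y$ for all $z$.

Every component of $\Sigma_{Y\cap U}$ dominates $Y$, and its lines lie in $Y$. By generic smoothness, its projection to $Y$ is a submersion on a dense open subset. That subset consists of free lines, and by the fibre dimension theorem it is dense in the general fibre.

So there is a dense open set $O\subset Y\cap U$ of smooth points of $Y$ such that, for every $y\in O$:

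- $Y(y)=Y$;
- the free lines are dense among the lines of $W$ through $y$.

*Step 3: vanishing propagates along lines.* Let $\deg f\le N$. The set $\{y\in O:\operatorname{ord}_y(f|_Y)>bN\}$ is Zariski closed in $O$. Let $Z_b$ be its closure in $Y$. We claim:
$$\text{if } b\ge1 \text{ and } y\in Z_b\cap O,\text{ then every line of } W \text{ through } y \text{ lies in } Z_{b-1}.\tag{5}$$

By density it suffices to treat a free line. The function $F(z,\tau)=f(z+\tau v(z))$ is a polynomial of degree at most $N$ in $\tau$, and it vanishes to order greater than $bN$ at $(y,0)$. Use local coordinates $z$ on $Y$. For $|\alpha|\le(b-1)N$, the polynomial $\partial_z^\alpha F(y,\tau)$ vanishes to order greater than $N$ at $\tau=0$, so it is identically zero.

For small $\tau$, the map $z\mapsto z+\tau v(z)$ is a local biholomorphism of $Y$ at $y$. Hence $y+\tau v(y)\in Z_{b-1}$ for all small $\tau$. This proves (5).

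*Step 4: the degree.* Fix $y\in O$ and a free line $\ell$ through $y$. One exists because $Y(y)\neq\{y\}$. The sweeping process started from $\ell$ stays in $Y$, and it ends at $Y(y)=Y$ after at most $i-1$ steps.

Each $Y_a$ meets $O$. So (5) and $(*)$ show that $Y_a\subset Z_b$ implies $Y_{a+1}\subset Z_{b-1}$ for $b\ge1$. Therefore $\ell\subset Z_{i-1}$ implies $Y\subset Z_0$, which means $f|_Y=0$.

Choose a smooth hypersurface germ $\Gamma\subset Y$ at $y$, transverse to $\ell$. The map $(z,\tau)\mapsto z+\tau v(z)$ is a local biholomorphism $\Gamma\times\mathbb C\to Y$ at $(y,0)$. So $\ell\subset Z_{i-1}$ holds if all $N+1$ coefficients of $F$ in $\tau$, restricted to $\Gamma$, vanish to order greater than $(i-1)N$ at $y$. Counting these linear conditions on $f$ gives
$$H_Y(N)\le(N+1)\binom{(i-1)N+i-1}{i-1}.$$
Since $H_Y(N)\sim(\deg Y)N^i/i!$, we get $\deg Y\le i(i-1)^{i-1}$. ∎

## 6. The structure of cores

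**Theorem 10.** For each $d\ge2$ there are constants $c,k_0>0$ with the following property. Let $Q\subset\mathbb C^d$ be a $(k,r)$-core with $k\ge k_0$ and $r\ge2$. Then there are a variety $W$, of dimension $j\ge2$ and degree at most $\delta_j$, and a $(k/2,r)$-core $Q'\subset Q$ such that:

1. $W$ contains every line of $L(Q')$, and at least $r$ lines of $W$ pass through a general point of $W$;
2. every polynomial of degree at most $ck$ that vanishes on $Q'$ vanishes on $W$;
3. $|L(Q')|\ge ck^{j-1}r^2$ and $|Q'|\ge ck^jr$.

*Proof.* Let $A$ be sufficiently large in terms of $d$. Take $k_0=A^{d+2}$, and put $D_j=k/A^{j+1}$. The $O(\cdot)$ constants below do not depend on $A$.

Say that $j\in\{0,\dots,d\}$ is *attained* if $Q$ contains a $(k-D_j,r)$-core of type $(j,D_j)$. Clearly $d$ is attained. The value $0$ is not, because $D_0<k-D_0$ and so the polynomials would vanish on whole lines. Let $j\ge1$ be the least attained value, and put $D=D_j$. Then $D_{j-1}=AD\le k/A$.

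Apply Lemma 7 to a core attaining $j$. Alternative (a) would show that $j-1$ is attained. So there are a $(k-O(D),r)$-core $Q'$ and polynomials $f_1,\dots,f_{d-j}$ of degree $O(D)$ that vanish on $Q'$ and have independent gradients there. If $j=d$, we skip Lemma 7 and take no polynomials. Replace $Q'$ by one of its connected components.

Every line of $L(Q')$ lies in $Z(f_1,\dots,f_{d-j})$. Every point of $Q'$ lies on exactly one component of this set, and that component has dimension $j$. By connectedness, a single component $W$ contains $Q'$ and all lines of $L(Q')$.

Suppose a polynomial of degree at most $AD$ vanishes on $Q'$ but not on $W$. Adding it to the $f_b$ shows that $j-1$ is attained, a contradiction. So
$$H_{Q'}(N)=H_W(N)\quad\text{for all }N\le AD.\tag{6}$$
Since $AD\ge k/A^d$, this proves assertion 2.

For assertion 3, take $N=\lfloor AD\rfloor$. Then $H_{Q'}(N)\ge\binom{N+j}j\ge(N+1)^j/j!$. Apply Lemma 4 to the $(k/2,r)$-core $Q'$; here $\theta\le1/2$.

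If $j=d$, then $W=\mathbb C^d$ and we are done. Otherwise take $g$ from Lemma 8, and put $U=W\setminus Z(g)$. Since $\deg g=O(D)$, (6) shows that $Q'$ meets $U$. Let $Q''$ be a connected component of $Q'\cap U$. It is a $(k-O(D),r)$-core.

Fix $x\in Q''$. By saturation and connectedness, $Y(x)$ contains $Q''$ and all lines of $L(Q'')$. Since $r\ge2$, its dimension is at least 2. By Lemma 9 its degree is at most $\delta_d$, so it is the zero set of polynomials of degree at most $\delta_d\le AD$.

If $Y(x)\ne W$, then $Q''$ shows that $j-1$ is attained. Hence $W=Y(x)$, so $j\ge2$ and $\deg W\le\delta_j$.

Finally, the $\lceil r\rceil$-fold fibre power of $\Sigma_U$ is flat over $U$, so its projection is Zariski open. The tuples of distinct lines form an open subset of it, which is nonempty over $x$. Its image is dense and open in $W$. This completes assertion 1. ∎

## 7. Proofs of Theorems 1 and 2

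**Proof of Theorem 2.** Let $P$ be the set of points on at least $r$ lines, and assume $m=|P|\ge1$. Put $r'=\lfloor r/2\rfloor+1\ge2$ and $k=rm/(2n)$. Since $I(P,L)\ge rm$, inequality (3) fails for $(k,r')$. So there is a $(k,r')$-core.

By Theorem 10, either $k<k_0$, or $\sigma_j\ge ck^{j-1}(r/2)^2$ for some $2\le j\le d$. Substituting into $m=2kn/r$ gives the bound. ∎

**Proof of Theorem 1.** Put $I=I(P,L)$, $k=I/(2n)$ and $r=I/(2m)$. We may assume that $k$ and $r$ exceed a large constant, since otherwise $I=O(m+n)$. By (3) there is a $(k,r)$-core.

It suffices to find $j$ with
$$k^{j-1}r^2=O(s_j),\tag{7}$$
because this says $I^{j+1}=O(m^2n^{j-1}s_j)$.

Take $W$ and $Q'$ from Theorem 10. If $\dim W\ge4$, or if $\dim W=3$ and $\deg W\le2$, then (7) is assertion 3. If $\dim W=2$, then $W$ has degree at most 2 and has at least three lines through its general point. So it is a plane, and (7) holds again.

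It remains to treat $\dim W=3$ with $3\le\deg W\le12$. We will find a core in a plane.

The variety $W$ is defined by boundedly many polynomials of degree at most 12. So each fibre $\Sigma_{\{x\}}$ has at most $r_1=12^d$ components. Call $x\in W$ *good* if, apart from at most $r_1$ exceptions, the lines of $W$ through $x$ lie in one plane contained in $W$. This includes the case of at most $r_1$ lines in all. Let $B$ be the set of points that are not good. By quantifier elimination, $B$ is constructible and is described by boundedly many polynomials of bounded degree.

We claim that $B$ is not dense in $W$. At a smooth point $x\in B$, the fibre $\Sigma_{\{x\}}\subset\mathbb P(T_xW)\cong\mathbb P^2$ contains a reduced curve of degree at least 2. So a general hyperplane through $x$ contains two lines of $W$ through $x$. If $B$ were dense, a general hyperplane section of $W$ would therefore be doubly ruled. By Bertini's theorem this section is an irreducible surface of degree $\deg W\ge3$. But a doubly ruled surface has degree at most 2; this is classical, and also follows from generic flatness and Lemma 9. The claim follows.

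Hence $B\subset Z(h)$ for a polynomial $h$ of bounded degree that does not vanish identically on $W$. By assertion 2 and cutting, $Q''=Q'\setminus Z(h)$ is a $(k/4,r)$-core of good points.

We may assume $r>2r_1$. Then each $p\in Q''$ lies on a plane $\pi_p\subset W$ that contains at least $r/2$ of the core's lines through $p$. It is the only plane of $W$ through $p$, since a second plane would give infinitely many exceptions. So $\pi_q=\pi_p$ for all $q\in Q''\cap\pi_p$.

Thus $Q''\cap\pi_p$ is a $(k/4,r/2)$-core for the core's lines in $\pi_p$. Corollary 5 gives (7) with $j=2$. ∎

**Sharpness.** Fix $2\le j\le d$ and large integers $k,R$, and put $r=R^{j-1}$. Write $[N]=\{1,\dots,N\}$. In $\mathbb R^j$ take the Elekes grid $[k]\times[2kR]^{j-1}$ and the lines $t\mapsto(t,b+tv)$ with $b\in[kR]^{j-1}$ and $v\in[R]^{j-1}$. Place $M$ generic translates of this configuration in $\mathbb R^d$, where $M=1$ if $j=d$, and $M=o(k^{d-j})$ otherwise. Then
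$$m\asymp Mk^jr,\qquad n=Mk^{j-1}r^2,\qquad I=kn.$$

The $i$-th term of the sum in Theorem 1 is comparable to $I\cdot\big(s_i/(k^{i-1}r^2)\big)^{1/(i+1)}$. A proper subvariety of bounded degree contains points of only $O(1)$ translates. So $s_i\asymp k^{j-1}r^2$ for $i=j$ and for $j<i<d$. For $i<j$, the Schwartz–Zippel bound applied to $b$ and to $v$ gives $s_i=O(k^{i-1}R^{2(i-1)})$.

So the $j$-th term is comparable to $I$, and every other term is $o(I)$ as $k,R\to\infty$.
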